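# A (3+ε)-Approximation for Euclidean k-Means by Local Search on Shifted Points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time $(3+\varepsilon)$-approximation for Euclidean $k$-means when both $k$ and the dimension are part of the input. The best previous ratio was $11/3+\varepsilon$. The algorithm runs ordinary swap-based local search $O(1/\varepsilon^2)$ times. Between runs it moves each point slightly away from the center that served it. This lowers the guarantee of $t$-swap local search from $(3+2/t)^2$ to $3+2/t+\varepsilon$. The shifts come from the drift regularizer that Cheng, Mo, Song and Ding introduced for fair clustering. With one parameter changed, the same algorithm gives a $(5+\varepsilon)$-approximation for fractional fair $k$-means and for $k$-sparse Wasserstein barycenters in arbitrary dimension, improving on $25/3+\varepsilon$.

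## 1. Introduction

An instance of *Euclidean $k$-means* consists of points $p_1,\dots,p_n\in\mathbb Q^d$, positive rational weights $\omega_1,\dots,\omega_n$, and an integer $1\le k\le n$. The task is to choose a set $S$ of $k$ centers minimizing
$$\sum_{j=1}^n\omega_j\min_{s\in S}|p_j-s|^2 .$$
In the *continuous* version the centers may lie anywhere in $\mathbb R^d$. In the *discrete* version they must come from a given finite set $F\subset\mathbb Q^d$ with $|F|\ge k$. We write $\mathrm{OPT}$ for the optimal cost.

### 1.1 Previous results

The polynomial-time approximation ratio has developed as follows, up to an additive $\varepsilon$.

| Ratio | Method | Source |
|---|---|---|
| $9$ | local search | Kanungo et al. [16] |
| $6.357$ | primal–dual | Ahmadian, Norouzi-Fard, Svensson, Ward [1] |
| $6.13$ | primal–dual | Grandoni et al. [13] |
| $5.912$ | primal–dual | Cohen-Addad, Esfandiari, Mirrokni, Narayanan [10] |
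| $3+2\sqrt2\approx5.83$ | greedy dual fitting | Charikar et al. [7] |
| $4$ | dual fitting; LP rounding | Charikar et al. [8]; Byrka et al. [5] |
| $3+\ln2\approx3.694$ | spectral dual fitting | Anand et al. [2], July 2026 |
| $11/3\approx3.667$ | randomized LP rounding | Byrka et al. [6], October 2026 |
| **3** | local search on shifted points | **this paper** |

To our knowledge, $11/3+\varepsilon$ is the best previous ratio for both versions. Both versions are APX-hard; see [11].

Kanungo et al. [16] proved the ratio $(3+2/t)^2$ for local search with swaps of size $t$. They also showed that no fixed swap size gives a ratio below $9$. For metric $k$-median, the same algorithm has ratio $3+2/t$ [3].

### 1.2 New results

**Theorem 1.** *For every fixed $\varepsilon>0$, there is a deterministic polynomial-time $(3+\varepsilon)$-approximation algorithm for weighted Euclidean $k$-means in arbitrary dimension, in both the continuous and the discrete version.*

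*More precisely, in the discrete version, for every integer $t\ge1$ and every $\varepsilon\in(0,1]$, the ratio $3+2/t+\varepsilon$ is achieved by $O(1/\varepsilon^2)$ runs of $t$-swap local search.*

Our second result concerns clustering under constraints. A *fractional clustering* is a nonnegative $n\times k$ matrix $\phi$ whose rows sum to $1$. Its cost with centers $z=(z_1,\dots,z_k)$, which need not be distinct, is
$$\mathrm{Cost}(\phi,z)=\sum_{j,\ell}\omega_j\phi_{j\ell}\,|p_j-z_\ell|^2 .$$

**Theorem 2.** *For every fixed $\varepsilon>0$, given only the weighted points and $k$, one can compute in deterministic polynomial time a list of $O(1/\varepsilon^2)$ sets of $k$ centers with the following property. For every fractional clustering $\phi$ and every $z\in(\mathbb R^d)^k$, there are a set $S$ in the list and $z'\in S^k$ such that*
$$\mathrm{Cost}(\phi,z')\le(5+\varepsilon)\,\mathrm{Cost}(\phi,z).$$

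In *$k$-means with homogeneous cluster constraints* [9], we are also given rational numbers $a_{ij}$. The task is to minimize $\mathrm{Cost}(\phi,z)$ subject to $\sum_j a_{ij}\phi_{j\ell}\ge0$ for all $i$ and $\ell$. Special cases are fractional fair $k$-means and the $k$-sparse Wasserstein barycenter problem [9, Sections 6 and 8].

**Corollary 3.** *For every fixed $\varepsilon>0$, fractional $k$-means with homogeneous cluster constraints has a deterministic polynomial-time $(5+\varepsilon)$-approximation in arbitrary dimension. In particular, so do fractional fair $k$-means and the $k$-sparse Wasserstein barycenter problem.*

The previous ratio was $2\rho+1+\varepsilon$, where $\rho$ is the ratio of a weighted $k$-means algorithm [9]. This is $25/3+\varepsilon$ for $\rho=11/3$, and it would still be $7+\varepsilon$ with Theorem 1.

### 1.3 The idea and its origin

Let $v$ list the vectors from the points to their centers in a local optimum. Let $w$ list the vectors from the points to the centroids of their optimal clusters. For large swaps, the classical analysis gives essentially
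$$\|v\|^2\le 3\|w\|^2-2\langle v,w\rangle .$$
Applying Cauchy–Schwarz to the last term gives $\|v\|\le3\|w\|$, hence the ratio $9$. The entire loss from $3$ to $9$ is due to this cross term, which depends on the unknown optimum.

Cheng, Mo, Song and Ding [9] met a cross term of the same form when reducing fair $k$-means to ordinary $k$-means. They cancel it by optimizing over mixtures of solutions, with an objective of the form $\mathbb E\|v\|^2+\lambda\|\mathbb Ev\|^2$. They call $\|\mathbb Ev\|^2$ the *drift*. A Frank–Wolfe step for this objective is a clustering problem on the shifted points $p-\lambda\,\mathbb Ev$. (Objectives of this form also occur in statistics, under the name $Q$-aggregation [12].)

In [9] the steps may use any number of centers, so they can be solved almost exactly by linear programming. Ordinary $k$-means is used there only as a black box.

We apply the regularizer to ordinary $k$-means itself. Each step is now as hard as the original problem, and we solve it only to local optimality. This leaves an error that depends on the shift, on the local optimum and on the unknown optimal partition. Our main observation is that, for a suitable random choice of test swaps, this error is governed by an orthogonal projection. It can therefore be absorbed into a quadratic potential that telescopes over the rounds. The potential involves the optimum and is used only in the analysis.

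The test swaps in Lemma 4 are those of [3, 16], in the form given by Gupta and Tangwongsan [14]. Lemma 9 is due to Inaba, Katoh and Imai [15]. Moving whole constrained clusters to centers computed without the constraints is an idea used by Bera et al. [4]. We include proofs of all lemmas.

## 2. The algorithm

Until Section 5 we consider the discrete version, with candidate set $F$.

**Notation.** Let $H=(\mathbb R^d)^n$, with inner product and norm
$$\langle a,b\rangle=\sum_j\omega_j\,a_j\cdot b_j,\qquad \|a\|^2=\langle a,a\rangle .$$
The input is the vector $p=(p_1,\dots,p_n)\in H$. For $x\in H$ and nonempty $S\subseteq F$, put
$$\mathrm{cost}(x,S)=\sum_j\omega_j\min_{s\in S}|x_j-s|^2 .$$

**Parameters.** The algorithm takes an integer $t\ge1$, an accuracy $\varepsilon\in(0,1]$ and a switch $\theta\in\{0,1\}$. Theorem 1 uses $\theta=0$ and Theorem 2 uses $\theta=1$. Set
$$\kappa=1+\frac1t,\qquad \beta=\kappa+\theta,\qquad \gamma=\frac{1+\kappa}{\beta},\qquad \eta=\frac1{\lceil131/\varepsilon\rceil},\qquad T=\frac1{\eta^2}.$$
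These satisfy
$$1\le\beta\le1+\kappa\le3,\qquad 1\le\gamma\le2,\qquad \beta\gamma=1+\kappa. \tag{1}$$

**Local search.** Two $k$-element sets $S,S'\subseteq F$ are *neighbors* if $|S\setminus S'|\le t$. We call $S$ a *local optimum for $x$* if every neighbor $S'$ satisfies
$$\mathrm{cost}(x,S')\ge\Bigl(1-\frac\eta k\Bigr)\mathrm{cost}(x,S). \tag{2}$$
To find one, start from any $k$-element subset of $F$ and move to a neighbor violating (2) as long as one exists.

> **Shifted local search.** Set $u^0=0\in H$. For $\tau=0,1,\dots,T-1$:
>
> 1. Let $x^\tau=p-u^\tau$. Compute a local optimum $S^\tau$ for $x^\tau$.
> 2. For each $j$, let $s^\tau_j$ be a center of $S^\tau$ nearest to the shifted point $x^\tau_j$. Put $v^\tau=s^\tau-p$.
> 3. Set $u^{\tau+1}=u^\tau+\eta\,(v^\tau-\gamma u^\tau)$.
>
> Output the list $S^0,\dots,S^{T-1}$.

The candidate set $F$ is never shifted. The analysis holds for every choice of local optima in step 1 and every way of breaking ties in step 2.

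The vector $\gamma u^\tau$ is an exponential moving average of the displacements $v^0,\dots,v^{\tau-1}$. Step 3 thus corresponds to the Frank–Wolfe update of [9] with $\lambda=1/\gamma$.

**Running time.** Let $L$ be the length of the input, including $F$. Each coordinate of $v^\tau$ is a difference of two input numbers, and $u^{\tau+1}=(1-\eta\gamma)u^\tau+\eta v^\tau$. So all weights and coordinates that occur can be written over a common denominator with $\mathrm{poly}(L,t,1/\varepsilon)$ bits.

It follows that every nonzero cost lies in $[2^{-b},2^b]$ for some $b=\mathrm{poly}(L,t,1/\varepsilon)$. Each move of the local search multiplies the cost by less than $1-\eta/k$, so one run makes $O(kb/\eta)$ moves. A set has $(k|F|)^{O(t)}$ neighbors. The total time is therefore
$$(k|F|)^{O(t)}\cdot\mathrm{poly}(L,t,1/\varepsilon). \tag{3}$$

## 3. What one local optimum guarantees

Fix a *comparison solution*. It consists of a partition $C_1,\dots,C_k$ of $\{1,\dots,n\}$ and centers $c_1,\dots,c_k\in F$. Parts may be empty, centers may coincide, and points need not be assigned to their nearest center.

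Let $\ell(j)$ be the index of the part containing $j$. Define $o,w\in H$ and the comparison cost $W$ by
$$o_j=c_{\ell(j)},\qquad w=o-p,\qquad W=\|w\|^2 .$$

The first lemma uses no geometry.

**Lemma 4 (test swaps).** *Let $S$ be a local optimum for $x\in H$, and let $\pi:\{1,\dots,k\}\to S$ be any map. Put*
$$D=\mathrm{cost}(x,S),\qquad A=\|x-o\|^2,\qquad B=\sum_j\omega_j\,|x_j-\pi(\ell(j))|^2 .$$
*Then $D\le A+\kappa(B-D)+\eta D$.*

*Proof.* Let $s_j\in S$ be nearest to $x_j$. Let $D_j,A_j,B_j$ be the contributions of point $j$ to $D,A,B$. Since $\pi$ takes values in $S$, we have $B_j\ge D_j$.

For $s\in S$ let $m_s=|\pi^{-1}(s)|$, and let $Z=\{s\in S:m_s=0\}$. Since $\sum_s m_s=k=|S|$, we have $|Z|=\sum_{s\notin Z}(m_s-1)$. Partition $Z$ into sets $Z_s$, for $s\in S\setminus Z$, with $|Z_s|=m_s-1$.

A *swap* is a pair $(R,I)$ with $R\subseteq S$, $I\subseteq\{1,\dots,k\}$ and $1\le|R|=|I|\le t$. It removes $R$ and inserts the centers $c_\ell$ with $\ell\in I$. For each $s\in S\setminus Z$ we create weighted swaps as follows.

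- If $m_s\le t$, create the swap $(\{s\}\cup Z_s,\ \pi^{-1}(s))$ with weight $1$.
- If $m_s>t$, create the swap $(\{z\},\{\ell\})$ with weight $1/(m_s-1)$, for every $z\in Z_s$ and $\ell\in\pi^{-1}(s)$.

This family has three properties.

(a) Each index $\ell$ is inserted with total weight exactly $1$. Hence the total weight of all swaps is at most $k$.

(b) Each center of $S$ is removed with total weight at most $\kappa$. This holds because $m_s/(m_s-1)\le1+1/t$ when $m_s>t$.

(c) In each swap $(R,I)$, if $\ell\notin I$ then $\pi(\ell)\notin R$. Indeed, a center $s\notin Z$ is removed only when all of $\pi^{-1}(s)$ is inserted.

Fix a swap $(R,I)$. The set $(S\setminus R)\cup\{c_\ell:\ell\in I\}$ has at most $k$ elements. Extend it arbitrarily to a $k$-element set $S'\subseteq F$, which is then a neighbor of $S$. Serve point $j$ by

- $c_{\ell(j)}$, if $\ell(j)\in I$;
- $\pi(\ell(j))$, if $\ell(j)\notin I$ and $s_j\in R$;
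- $s_j$, otherwise.

By (c), all these centers lie in $S'$. Using (2) and $B_j\ge D_j$, we get
$$-\frac{\eta D}{k}\ \le\ \mathrm{cost}(x,S')-D\ \le\sum_{j:\,\ell(j)\in I}(A_j-D_j)+\sum_{j:\,s_j\in R}(B_j-D_j).$$
Multiply by the weight of the swap and sum over all swaps. By (a), (b) and $B_j\ge D_j$, we obtain $-\eta D\le(A-D)+\kappa(B-D)$. ∎

Let $\Pi:H\to H$ average over the comparison clusters:
$$(\Pi a)_j=\frac{1}{\omega(C_{\ell(j)})}\sum_{i\in C_{\ell(j)}}\omega_i a_i,\qquad\text{where }\ \omega(C)=\sum_{i\in C}\omega_i .$$
This is the orthogonal projection onto the vectors that are constant on each cluster. Let $Q=\mathrm{Id}-\Pi$ be the complementary orthogonal projection. Since $o$ is constant on each cluster, $Qo=0$. Hence
$$Qp=-Qw. \tag{4}$$

Given $s=(s_1,\dots,s_n)\in S^n$, define a random map $\pi_s:\{1,\dots,k\}\to S$ as follows. If $C_\ell$ is nonempty, draw $i\in C_\ell$ with probability $\omega_i/\omega(C_\ell)$ and set $\pi_s(\ell)=s_i$. If $C_\ell$ is empty, choose $\pi_s(\ell)\in S$ arbitrarily.

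**Lemma 5 (reassignment identity).** *For every $y\in H$,*
$$\mathbb E\sum_j\omega_j\,|y_j-\pi_s(\ell(j))|^2=\|y-s\|^2+2\langle Qy,Qs\rangle .$$

*Proof.* By the definition of $\pi_s$,
$$\mathbb E\,\pi_s(\ell(j))=(\Pi s)_j,\qquad \mathbb E\sum_{j\in C_\ell}\omega_j|\pi_s(\ell)|^2=\sum_{i\in C_\ell}\omega_i|s_i|^2 .$$
Expanding the squares, the left side of the lemma equals
$$\|y\|^2+\|s\|^2-2\langle y,\Pi s\rangle=\|y-s\|^2+2\langle y,Qs\rangle .$$
Finally $\langle y,Qs\rangle=\langle Qy,Qs\rangle$, because $Q$ is an orthogonal projection. ∎

Now consider one round of the algorithm and drop the superscript $\tau$. Thus $x=p-u$ and $s=p+v$. By (4),
$$x-s=-(u+v),\qquad x-o=-(u+w),\qquad Qx=-Q(u+w),\qquad Qs=-Q(w-v). \tag{5}$$

The quantity we will bound is
$$G=\|v\|^2+2\theta\,\langle Qw,\,w-v\rangle . \tag{6}$$
It has the following meaning.

- If $\theta=0$, then $G=\sum_j\omega_j|p_j-s_j|^2\ge\mathrm{cost}(p,S)$. So $G$ bounds the cost of $S$ on the *original* points.
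- If $\theta=1$, then Lemma 5 with $y=p$, together with (4) and (5), gives
$$G=\mathbb E\sum_j\omega_j\,|p_j-\pi_s(\ell(j))|^2. \tag{7}$$
This is the expected cost of sending each comparison cluster, as a whole, to one center of $S$.

In both cases
$$\|v\|^2\le2G. \tag{8}$$
This is clear for $\theta=0$. For $\theta=1$ it follows from $2G-\|v\|^2=\|v-2Qw\|^2$.

Define
$$M=\mathrm{Id}+\kappa Q,\qquad g(u)=Mu+\beta Qw .$$
The operator $M$ is self-adjoint, and
$$\|a\|^2\le\langle a,Ma\rangle\le3\|a\|^2\qquad\text{for all }a\in H. \tag{9}$$

**Lemma 6 (one round).** *In every round,*
$$G\le W+2\langle g(u),\,w-v\rangle+\eta\|u+v\|^2 .$$

*Proof.* Apply Lemma 4 with $\pi=\pi_s$ and take expectations. Since $s_j$ is nearest to $x_j$, we have $D=\|x-s\|^2$. Lemma 5 with $y=x$ then gives $\mathbb EB-D=2\langle Qx,Qs\rangle$. Substituting (5),
$$\|u+v\|^2\le\|u+w\|^2+2\kappa\langle Q(u+w),\,w-v\rangle+\eta\|u+v\|^2 .$$
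Expand the first two squares and cancel $\|u\|^2$:
$$\|v\|^2\le\|w\|^2+2\bigl\langle u+\kappa Qu+\kappa Qw,\ w-v\bigr\rangle+\eta\|u+v\|^2 .$$
Add $2\theta\langle Qw,w-v\rangle$ to both sides and use $\beta=\kappa+\theta$. ∎

## 4. Averaging over the rounds

Step 3 moves $u$ in the direction $e=v-\gamma u$. Accordingly, we split
$$w-v=(w-\gamma u)-e .$$
In the first part, the choice of $\gamma$ cancels the cross term between $u$ and $Qw$. The second part telescopes.

**Lemma 7 (cancellation).** *For every $u\in H$,*
$$2\langle g(u),\,w-\gamma u\rangle\le2\beta W-\tfrac32\|u\|^2 .$$

*Proof.* Since $M$ is self-adjoint and $\langle Qw,w\rangle=\|Qw\|^2$,
$$\langle g(u),\,w-\gamma u\rangle=\langle u,\ Mw-\beta\gamma\,Qw\rangle+\beta\|Qw\|^2-\gamma\langle u,Mu\rangle .$$
By (1), $Mw-\beta\gamma\,Qw=w+\kappa Qw-(1+\kappa)Qw=\Pi w$. Using $\beta\ge1$, $\gamma\ge1$ and (9),
$$2\langle u,\Pi w\rangle\le\tfrac12\|u\|^2+2\beta\|\Pi w\|^2,\qquad 2\gamma\langle u,Mu\rangle\ge2\|u\|^2 .$$
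The claim follows from $\|\Pi w\|^2+\|Qw\|^2=W$. ∎

**Proposition 8.** *Let $G^\tau$ be the value of (6) in round $\tau$. For every execution of the algorithm and every comparison solution,*
$$\frac1T\sum_{\tau=0}^{T-1}G^\tau\le\Bigl(3+2\theta+\frac2t+\varepsilon\Bigr)W .$$

*Proof.* Define the potential
$$\Phi(u)=\langle u,Mu\rangle+2\beta\langle Qw,u\rangle .$$
We have $\Phi(0)=0$. Moreover, for every $u$, by (1),
$$\Phi(u)\ \ge\ (1+\kappa)\|Qu\|^2-2\beta\|Qw\|\,\|Qu\|\ \ge\ -\frac{\beta^2}{1+\kappa}\|Qw\|^2\ \ge\ -3W. \tag{10}$$

Consider one round. Let $e=v-\gamma u$, so the next shift is $u^+=u+\eta e$. Since $M$ is self-adjoint,
$$\Phi(u^+)-\Phi(u)=2\eta\langle g(u),e\rangle+\eta^2\langle e,Me\rangle .$$
By (9) and $\gamma\le2$, we have $\langle e,Me\rangle\le3\|e\|^2\le6\|v\|^2+24\|u\|^2$. Therefore
$$-2\langle g(u),e\rangle\le\frac{\Phi(u)-\Phi(u^+)}{\eta}+6\eta\|v\|^2+24\eta\|u\|^2 . \tag{11}$$

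Substitute $w-v=(w-\gamma u)-e$ in Lemma 6. Then apply Lemma 7, inequality (11), and $\|u+v\|^2\le2\|u\|^2+2\|v\|^2$. This gives
$$G\le(1+2\beta)W+\frac{\Phi(u)-\Phi(u^+)}{\eta}+8\eta\|v\|^2+\bigl(26\eta-\tfrac32\bigr)\|u\|^2 .$$
The last term is nonpositive because $\eta\le1/131$. By (8), $8\eta\|v\|^2\le16\eta G$. Hence, for every $\tau$,
$$(1-16\eta)\,G^\tau\le(1+2\beta)W+\frac{\Phi(u^\tau)-\Phi(u^{\tau+1})}{\eta}.$$

Average over $\tau$. By $\Phi(u^0)=0$, inequality (10) and $T=1/\eta^2$,
$$(1-16\eta)\,\frac1T\sum_\tau G^\tau\le(1+2\beta)W+\frac{3W}{\eta T}=(1+2\beta+3\eta)\,W .$$
Put $\alpha=1+2\beta=3+2\theta+2/t$, so $\alpha\le7$. Since $1-16\eta\ge115/131$,
$$\frac{\alpha+3\eta}{1-16\eta}=\alpha+\frac{(16\alpha+3)\,\eta}{1-16\eta}\le\alpha+\frac{115\,\eta}{1-16\eta}\le\alpha+131\eta\le\alpha+\varepsilon .$$
This proves the proposition. ∎

## 5. Proofs of the main results

To handle unrestricted centers we use the standard candidate set of [15]. For an integer $r\ge1$, let $F_r$ be the set of all means $\frac1r(p_{i_1}+\dots+p_{i_r})$, with repeated indices allowed. If this set has fewer than $k$ elements, add small integer points until it has $k$. Then $k\le|F_r|\le n^r$.

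**Lemma 9.** *For all $\mu_1,\dots,\mu_n\ge0$ and all $z\in\mathbb R^d$, some $c\in F_r$ satisfies*
$$\sum_j\mu_j|p_j-c|^2\le\Bigl(1+\frac1r\Bigr)\sum_j\mu_j|p_j-z|^2 .$$

*Proof.* The case $\mu=0$ is trivial, so assume $\sum_j\mu_j=1$. Let $\bar p=\sum_j\mu_jp_j$ and $\sigma^2=\sum_j\mu_j|p_j-\bar p|^2$. For every $y\in\mathbb R^d$,
$$\sum_j\mu_j|p_j-y|^2=\sigma^2+|y-\bar p|^2 .$$
Let $c$ be the mean of $r$ points drawn independently according to $\mu$. Then $c\in F_r$ and $\mathbb E|c-\bar p|^2=\sigma^2/r$. So some outcome has cost at most $(1+1/r)\sigma^2$, while the cost of $z$ is at least $\sigma^2$. ∎

### Proof of Theorem 1

*Discrete version.* Run the algorithm with $\theta=0$ and return the set $S^\tau$ that minimizes $\mathrm{cost}(p,S^\tau)$. Take an optimal solution as the comparison solution, so that $W=\mathrm{OPT}$. Since $\mathrm{cost}(p,S^\tau)\le G^\tau$, Proposition 8 gives
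$$\min_\tau\mathrm{cost}(p,S^\tau)\le\Bigl(3+\frac2t+\varepsilon\Bigr)\mathrm{OPT}.$$
Using accuracy $\varepsilon/2$ and $t=\lceil4/\varepsilon\rceil$ gives the ratio $3+\varepsilon$. By (3), the running time is polynomial for fixed $\varepsilon$.

*Continuous version.* Assume $\varepsilon\le1$ and let $\delta=\varepsilon/9$. Run the discrete algorithm with accuracy $\delta$, swap size $t=\lceil2/\delta\rceil$ and candidate set $F_r$, where $r=\lceil1/\delta\rceil$.

Apply Lemma 9 to each cluster of an optimal continuous solution. This shows that the discrete optimum over $F_r$ is at most $(1+\delta)\mathrm{OPT}$. The output therefore costs at most
$$(3+2\delta)(1+\delta)\,\mathrm{OPT}\le(3+\varepsilon)\,\mathrm{OPT}.$$
By (3), the running time is $n^{O(1/\varepsilon^2)}$ times a polynomial in the input length and $1/\varepsilon$. ∎

### Proof of Theorem 2

Use the same $\delta$, $t$ and $F_r$ as in the continuous case, but run the algorithm with $\theta=1$. Output the whole list $S^0,\dots,S^{T-1}$.

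Fix $\phi$ and $z$. For each $\ell$, apply Lemma 9 to $z_\ell$ with weights $\mu_j=\omega_j\phi_{j\ell}$. This gives $c=(c_1,\dots,c_k)\in F_r^k$ with
$$\mathrm{Cost}(\phi,c)\le(1+\delta)\,\mathrm{Cost}(\phi,z).$$

For the analysis only, split each point $j$ into copies $(j,\ell)$, one for each $\ell$ with $\phi_{j\ell}>0$. The copy $(j,\ell)$ has position $p_j$ and weight $\omega_j\phi_{j\ell}$. In round $\tau$, give every copy of $j$ the shift $u^\tau_j$ and the center $s^\tau_j$.

The weights of the copies of $j$ sum to $\omega_j$, so splitting changes none of the values $\mathrm{cost}(x^\tau,S)$. Our execution is therefore also a valid execution on the split instance, with the same sets $S^\tau$.

On the split instance, take the comparison solution whose $\ell$-th cluster consists of the copies $(j,\ell)$ and has center $c_\ell$. Its cost is $W=\mathrm{Cost}(\phi,c)$. By Proposition 8, some round $\tau$ has $G^\tau\le(5+2\delta)W$.

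By (7), $G^\tau$ is the expectation of $\mathrm{Cost}(\phi,z')$ over a random $z'\in(S^\tau)^k$. Hence some $z'\in(S^\tau)^k$ satisfies
$$\mathrm{Cost}(\phi,z')\le(5+2\delta)(1+\delta)\,\mathrm{Cost}(\phi,z)\le(5+9\delta)\,\mathrm{Cost}(\phi,z).$$
Since $9\delta=\varepsilon$, the theorem follows. ∎

### Proof of Corollary 3

For fixed centers, finding the cheapest feasible fractional clustering is a linear program. Solve it for each set in the list of Theorem 2 and return the best solution.

Let $(\phi,z)$ be any feasible solution, and let $S$ and $z'$ be given by Theorem 2. Assign to each $s\in S$ the sum of those columns $\ell$ of $\phi$ for which $z'_\ell=s$. The rows still sum to $1$. The constraints are homogeneous and linear, so they hold for sums of feasible columns and for the zero column.

The linear program for $S$ thus has a feasible solution of cost $\mathrm{Cost}(\phi,z')\le(5+\varepsilon)\,\mathrm{Cost}(\phi,z)$. ∎

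## 6. Concluding remarks

Every shifted point is a rational linear combination of input points and candidates. The algorithm can therefore be run from their Gram matrix alone, and Theorem 1 also holds for kernel $k$-means with a rational positive semidefinite kernel matrix.

We do not claim that $3$ is the approximation threshold of Euclidean $k$-means. The known hardness factors [11] are well below $3$. For fractional fair $k$-means in arbitrary dimension, Corollary 3 and the $(3-\varepsilon)$-hardness of [9] place the threshold between $3$ and $5$, assuming $\mathrm P\ne\mathrm{NP}$.
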